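\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Calabi-Yau equation on almost K\"ahler four-manifolds]
{The Calabi-Yau equation on almost K\"ahler four-manifolds:\\
{\small solvability for an open dense set of volume forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
{\footnotesize Let $J$ be an almost complex structure tamed by a symplectic form
$\Omega$ on a closed four-manifold with $b^+=1$. A conjecture of Donaldson predicts
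that every normalized volume form is the square of a smooth $J$-compatible
symplectic form in $[\Omega]$. We prove this, for every such $J$, on a set of
smooth volume forms which is open and dense in the $L^1$ topology. The main step
is an a priori estimate for volume forms that are close to a given one only in a
weak norm. The conjecture for all volume forms is not proved here.}
\end{abstract}

\maketitle

\section{Introduction}

By Yau's theorem \cite{Y}, the volume form of a K\"ahler metric in a given class
can be prescribed freely. Donaldson \cite{D} conjectured that in real dimension
four Yau's a priori estimates do not need the complex structure to be integrable.
Let $M$ be a closed connected four-manifold, and let $J$ be an almost complex
structure tamed by a symplectic form $\Omega$. Given a smooth positive volume form
$\sigma$ with $\int_M\sigma=\int_M\Omega^2$, the equation is
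\begin{equation}\label{CY}
\omega^2=\sigma,\qquad [\omega]=[\Omega],\qquad
\omega\ \text{symplectic and compatible with } J.
\end{equation}
The conjecture asks for $C^\infty$ bounds on $\omega$ in terms of $\Omega$, $J$ and
$\sigma$. When $b^+=1$, such bounds would imply that \eqref{CY} always has a
solution \cite[\S2]{TW1}.

\smallskip

Weinkove \cite{W} solved \eqref{CY} when $b^+=1$ and the Nijenhuis tensor is small
in terms of $\sigma$. Tosatti-Weinkove-Yau \cite{TWY} proved the estimates under a
positive curvature condition, and invariant data on torus bundles were treated in
\cite{TW2,FLSV,TW3}. In general, the conjecture has been reduced to an integral
bound for a scalar potential \cite{TWY,TW3,GP}. One of its expected consequences,
that a tamed $J$ has some compatible symplectic form, was recently proved by OpenAI
\cite{O} by a method which does not prescribe the volume form. For an arbitrary
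$J$, the only volume forms that we know to be treated in the literature are
perturbations of the volume form of a compatible symplectic form, small in a
H\"older norm, which are given by the implicit function theorem.

\smallskip

We first fix the setting. Assume that $\Omega$ is compatible with $J$, and put
$g=\Omega(\cdot,J\cdot)$, $dV=\Omega^2/2$ and $V=\int_MdV$. Let $\cH^+$ be the
space of self-dual harmonic forms of $g$. Let $\cZ_J^-$ be the space of closed
$2$-forms $\alpha$ with $\alpha(J\cdot,J\cdot)=-\alpha$, and put
$h_J^-=\dim\cZ_J^-$. Anti-invariant forms are self-dual and pointwise orthogonal
to $\Omega$, so
$$\mathbb R\Omega\oplus\cZ_J^-\subset\cH^+,\qquad h_J^-\le b^+-1.$$
Equality is automatic if $b^+=1$. For a smooth $4$-form $\varpi$ we define
\begin{equation}\label{norm}
\|\varpi\|_*=\sup\Big\{\int_Mv\,\varpi:\ v\in C^\infty(M),\ \sup_M|v|\le1,\
\int_M|dv|^2dV\le1\Big\}.
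\end{equation}
Another choice of $g$ gives an equivalent norm. This norm is at most the $L^1$
norm, and it is much weaker. If $\sigma_k=e^{F_k}\Omega^2$ have bounded Nash-Yau
entropy $\int_M|F_k|^p\sigma_k$ for some $p>0$, then
\begin{equation}\label{weak}
\sigma_k\to\sigma\ \text{weakly as measures}\quad\Longrightarrow\quad
\|\sigma_k-\sigma\|_*\to0.
\end{equation}
Indeed, the densities $e^{F_k}$ are uniformly integrable, while the test functions
in \eqref{norm} are uniformly bounded and precompact in $L^1$.

\smallskip

In the K\"ahler setting, Guo-Phong-Song-Sturm \cite{GPSS} showed how to close an
estimate which has an uncontrolled $L^1$ norm on its right side. They compare the
function with an auxiliary potential and integrate over a superlevel set. Since
this set has at most half of the volume, the $L^1$ norm comes back with a
coefficient less than $1$ and can be absorbed. We use this absorption idea for
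\eqref{CY}. Their auxiliary complex Monge-Amp\`ere equation is replaced here by
two linear equations. The new ingredient is a cancellation in the singular integral
which measures the failure of the $\partial\dbar$-lemma.

\begin{proposition}\label{mainprop}
Let $(M,\Omega,J)$ be a closed almost K\"ahler four-manifold. There is
$\varepsilon=\varepsilon(M,\Omega,J)>0$ such that the following hold for every
smooth volume form $\sigma=e^F\Omega^2$ with $\|\sigma-\Omega^2\|_*\le\varepsilon$.
\begin{enumerate}
\item If $\omega$ is a $J$-compatible symplectic form with $\omega^2=\sigma$ and
$[\omega]\in[\Omega]+\cH^+$, then
$$C^{-1}\Omega\le\omega\le C\Omega,\qquad C=C(M,\Omega,J,\|F\|_{C^2}).$$
All derivatives of $\omega$ are bounded in terms of $(M,\Omega,J)$ and bounds for
$F$ and its derivatives.
\smallskip
\item Such a form $\omega$ exists and is unique.
\end{enumerate}
\end{proposition}

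The point is that $\varepsilon$ does not depend on $F$. The density may have
arbitrarily high peaks of small mass, or rapid oscillations of any fixed amplitude.
There is no assumption on $b^+$, on the curvature or on the Nijenhuis tensor.

\begin{definition}
Let $\cV$ be the set of smooth positive volume forms $\sigma$ with
$\int_M\sigma=\int_M\Omega^2$. Let $\cS\subset\cV$ be the set of those $\sigma$
for which \eqref{CY} has a smooth solution.
\end{definition}

Our main result combines Proposition \ref{mainprop} with a duality argument.

\begin{theorem}\label{mainthm}
Suppose that $b^+=1$ and $\Omega$ tames $J$, or that $h_J^-=b^+-1$ and $\Omega$ is
compatible with $J$. Then $\cS$ is open and dense in $\cV$ for the $L^1$ topology.
More precisely, the following hold.
\begin{enumerate}
\item $\cS$ is open in $\cV$ for the norm $\|\cdot\|_*$. Each point of $\cS$ has a
$\|\cdot\|_*$-neighborhood on which the solutions obey $C^\infty$ a priori bounds
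as in Proposition \ref{mainprop}.
\medskip
\item For every $\sigma\in\cV$ and $0<t<1$, there is $\sigma'\in\cS$ with
$\sigma'\ge t\sigma$ on $M$.
\medskip
\item For every $\sigma\in\cV$ and $\eta>0$, there is a smooth $J$-compatible
symplectic form $\omega\in[\Omega]$ on $M$ such that $\omega^2=\sigma$ outside a
closed set of volume at most $\eta$.
\end{enumerate}
If instead $\Omega$ is compatible with $J$ and $h_J^-<b^+-1$, then $\cS$ is not
dense in $\cV$, even for $\|\cdot\|_*$.
\end{theorem}

Thus, on an almost K\"ahler four-manifold, \eqref{CY} is solvable for an
$L^1$-open and dense set of volume forms if and only if $h_J^-=b^+-1$. Solvability
under this condition is posed as a question in \cite[\S1]{WZZZ}.

Theorem \ref{mainthm} settles the existence problem generically in this sense. It
falls short of Donaldson's full conjecture: we do not prove that $\cS=\cV$, or that
$\cS$ is dense in the $C^\infty$ topology. Proposition \ref{mainprop} is independent
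of \cite{O}. The density statement and the passage from taming to compatible forms
use results of \cite{O}, which are stated in Section \ref{secthm}.

\section{Proof of Proposition \ref{mainprop}}\label{secprop}

For a $1$-form $a$ put $Ja=-a\circ J$, and let $d^c=Jd$ on functions. Let $R$ be
the projection onto anti-invariant $2$-forms. The form $Rdd^cu$ is the Nijenhuis
tensor applied to $du$, up to a constant factor and a rotation by $J$, so
\begin{equation}\label{nij}
|Rdd^cu|\le C|du|.
\end{equation}
If $\chi$ is a compatible symplectic form and $dV_\chi=\chi^2/2$, then
\begin{equation}\label{ident}
a\wedge Jb\wedge\chi=\langle a,b\rangle_\chi\,dV_\chi,\qquad
d(Jb)\wedge\chi=(\dv_\chi b)\,dV_\chi .
\end{equation}
The self-dual forms of the metric $\chi(\cdot,J\cdot)$ are spanned by $\chi$ and the
anti-invariant forms. Norms without a subscript refer to $g$.

Let $\omega$ be a compatible symplectic form with $\omega^2=e^F\Omega^2$ and with
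eigenvalues $\lambda_1,\lambda_2$ relative to $\Omega$. We write
$$f=\frac{\omega\wedge\Omega}{\Omega^2}=\frac{\lambda_1+\lambda_2}2,\qquad
\tau=\frac1{\lambda_1}+\frac1{\lambda_2}=2e^{-F}f,\qquad
\delta=\|\omega^2-\Omega^2\|_*^{1/2}.$$
For every $1$-form $a$ we have
\begin{equation}\label{compare}
|a|_\omega^2\le\tau|a|^2,\qquad |a|^2\le2f|a|_\omega^2,\qquad
|\omega|\le2f,\qquad f\ge e^{F/2}.
\end{equation}
In this section $C$ depends only on $(M,\Omega,J)$, and $C_F$ may also depend on
$\|F\|_{C^2}$.

The following differential inequality is proved in \cite[\S3]{TWY}. It is
important for us that $\kappa$ comes only from the curvature and torsion of the
canonical connection of $(g,J)$.

\begin{lemma}\label{twy}
There is $\kappa=\kappa(M,\Omega,J)\ge1$ such that
$$\Delta_\omega\log f\ge-\kappa\tau-\frac{\kappa+|\Delta_gF|}{f}.$$
\end{lemma}

We first show that $\omega$ is weakly close to $\Omega$ when $\delta$ is small.
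The use of the metric $\omega+\Omega$ goes back to an observation of Donaldson
recorded in \cite[Remark 6.1]{W}.

\begin{lemma}\label{stab}
If $\delta\le1$ and $([\omega]-[\Omega])^2\ge0$, then
$([\omega]-[\Omega])^2\le C\delta^2$ and
\begin{equation}\label{fweak}
\Big|\int_M\zeta\,(f-1)\,dV\Big|\le C\delta\,\|\zeta\|_{C^1}
\qquad\text{for all }\zeta\in C^1(M).
\end{equation}
\end{lemma}

\begin{proof}
Put $\chi=\omega+\Omega$. Taking $v=1$ in \eqref{norm}, we see that
$$\int_M\chi^2=2\int_M\omega^2+2\int_M\Omega^2-([\omega]-[\Omega])^2\le C.$$
Let $u$ solve the auxiliary equation
\begin{equation}\label{aux}
dd^cu\wedge\chi-u\,\chi^2=\omega^2-\Omega^2,
\end{equation}
that is, $\frac12\Delta_\chi u-u=(\omega^2-\Omega^2)/\chi^2$. The right side lies in
$[-1,1]$, so $|u|\le1$ by the maximum principle. Multiplying \eqref{aux} by $-u$
and integrating gives
$$\mathcal E:=\int_Mdu\wedge d^cu\wedge\chi+\int_Mu^2\chi^2
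=-\int_Mu\,(\omega^2-\Omega^2).$$
As $\chi\ge\Omega$, we have $\int_M|du|^2dV\le\mathcal E$. Hence
$\mathcal E\le\delta^2\max(1,\mathcal E^{1/2})$, and so $\mathcal E\le\delta^2$.

Consider the closed form $\gamma=\omega-\Omega-dd^cu$. By \eqref{aux},
$\gamma\wedge\chi=-u\chi^2$. Its self-dual part for the metric of $\chi$ is
therefore $\gamma^+=-u\chi-Rdd^cu$. An anti-invariant form $\alpha$ satisfies
$|\alpha|^2_\chi dV_\chi=\alpha^2=|\alpha|^2dV$. So \eqref{nij} gives
$\|\gamma^+\|^2_{L^2(\chi)}\le C\mathcal E$. Moreover
$$0\le([\omega]-[\Omega])^2=\int_M\gamma^2
=\|\gamma^+\|^2_{L^2(\chi)}-\|\gamma^-\|^2_{L^2(\chi)}.$$
This proves the first assertion, and shows that $\|\gamma\|_{L^2(\chi)}\le C\delta$.
Since $|\Omega|_\chi\le\sqrt2$ and $\chi$ has bounded volume,
$\int_M|\gamma\wedge\Omega|\le C\delta$. Now \eqref{fweak} follows from
\[
2\int_M\zeta(f-1)\,dV=\int_M\zeta\,\gamma\wedge\Omega
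-\int_M\langle d\zeta,du\rangle\,dV.\qedhere
\]
\end{proof}

For $x\in M$ let $z$ be normal coordinates of $g$ at $x$, where $T_xM$ is identified
unitarily with $\mathbb C^2$. Put $B_r=\{|z|<r\}$ and
$$\nu(x,r)=r^{-2}\int_{B_r}f\,dV.$$
A bound for $\nu$ does not control $\int f|z|^{-2}dV$, since every dyadic scale can
contribute the same amount. The next lemma shows that there is no such loss for
certain kernels of the same size. Its first inequality comes from the usual
monotonicity argument for Lelong numbers.

\begin{lemma}\label{cancel}
There is $r_0=r_0(M,\Omega,J)>0$ such that, for $x\in M$, $0<r\le r_0$ and every
homogeneous holomorphic quadratic polynomial $q$ with $|q(z)|\le|z|^2$,
$$\int_{B_r}\frac f{|z|}\,dV\le Cr\,\nu(x,r),\qquad
\Big|\int_{B_r}\frac{q(z)}{|z|^4}\,f\,dV\Big|\le C\,\nu(x,r).$$
\end{lemma}

\begin{proof}
In this proof $\partial$, $\dbar$ and bidegrees refer to the constant structure
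$J_0=J(x)$. Put $\rho=|z|^2$ and
$$\Omega_0=\frac i2\,\partial\dbar\rho,\qquad \Theta=\frac i2\,\partial\dbar\log\rho.$$
Then $\Theta\ge0$, $|\Theta|\le C|z|^{-2}$ and $|J-J_0|+|\Omega-\Omega_0|\le C|z|$.
As $\omega$ is compatible with $J$,
\begin{equation}\label{almost}
|\omega^{2,0}|\le C|z|f,\qquad \omega^{1,1}\ge-C|z|f\,\Omega_0,\qquad
\omega\wedge\Theta\ge-\frac{Cf}{|z|}\,dV.
\end{equation}
Let $m(s)=s^{-2}\int_{B_s}\omega\wedge\Omega_0$ and $m^*(r)=\sup_{s\le r}m(s)$. For
small $r_0$, $m(s)$ is comparable to $\nu(x,s)$. Since $\omega$ is smooth, $m(s)\to0$
as $s\to0$ and $m^*(r)<\infty$. Summing over dyadic annuli, we get
$\int_{B_r}f|z|^{-1}dV\le Cr\,m^*(r)$.

On $\partial B_s$ we have $\dbar\log\rho=s^{-2}\dbar\rho$. Stokes' theorem and
\eqref{almost} therefore give, for $s<r$,
$$m(r)-m(s)=\int_{B_r\setminus B_s}\omega\wedge\Theta\ge-Cr\,m^*(r).$$
For small $r_0$ it follows that $m^*(r)\le2m(r)$, which proves the first inequality.
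Letting $s\to0$ and using \eqref{almost} again, we also obtain
\begin{equation}\label{FS}
\int_{B_r}|\omega\wedge\Theta|\le C\nu(x,r).
\end{equation}

Next let $\alpha=\frac i2\,q\,\rho^{-2}\partial\rho$. Since $q$ is holomorphic,
$$\dbar\alpha=\frac i2\,q\Big(-\frac{\partial\dbar\rho}{\rho^2}
+\frac{2\,\partial\rho\wedge\dbar\rho}{\rho^3}\Big)
=\frac q{\rho^2}\,\Omega_0-\frac{2q}\rho\,\Theta.$$
In other words,
\begin{equation}\label{key}
\frac q{|z|^4}\,\Omega_0=\frac{2q}{|z|^2}\,\Theta-\partial\alpha+d\alpha.
\end{equation}
Wedge \eqref{key} with $\omega$ and integrate over $B_r$. The first term on the
right is controlled by \eqref{FS}. The form $\partial\alpha$ has type $(2,0)$ and
size $O(|z|^{-2})$, so $|\partial\alpha\wedge\omega|\le Cf|z|^{-1}dV$ by
\eqref{almost}. For the last term we apply Stokes' theorem twice. The origin does
not contribute, because $|\alpha|\le C|z|^{-1}$, and we find
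$$\int_{B_r}d\alpha\wedge\omega
=\frac i{2r^4}\int_{\partial B_r}q\,\partial\rho\wedge\omega
=\frac i{2r^4}\int_{B_r}d(q\,\partial\rho)\wedge\omega.$$
This is at most $C\nu(x,r)$ in absolute value. Finally,
$\Omega_0\wedge\omega=(2+O(|z|))f\,dV$. The first inequality bounds the error terms,
and the second inequality follows.
\end{proof}

We can now write $\omega$ in terms of a potential, with an error which is small in
$L^\infty$. The decomposition is that of \cite[\S2]{W}. What is added here is the
bound on $\beta$.

\begin{lemma}\label{decomp}
Suppose that $[\omega]=[\Omega+h]$ with $h\in\cH^+$, and that $\delta$ is smaller
than a constant depending on $(M,\Omega,J)$. Then
\begin{equation}\label{dec}
\omega=\Omega+h+dJ(d\varphi+\beta)
\end{equation}
for a smooth function $\varphi$ and a smooth $1$-form $\beta$, and
$$\varphi\le C,\qquad\|\varphi\|_{L^1}\le C,\qquad\sup_M|h|\le C\delta,\qquad
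\sup_M|\beta|\le C\delta^{2/5}.$$
\end{lemma}

\begin{proof}
We have $[h]^2=\|h\|^2_{L^2}\ge0$, and $\cH^+$ has finite dimension. So Lemma
\ref{stab} applies and gives $|h|\le C\delta$ and $\int_Mf\,dV\le C$.

Let $\Box=dd^*+d^*d$ be the Hodge Laplacian of $g$, and let $G$ be its Green
operator. The form $\gamma=\omega-\Omega-h$ is exact, and its $g$-self-dual part is
$\gamma^+=(f-1)\Omega-h$. Hence $d^*\gamma=2d^*\gamma^+=-2Jdf$ and
$\gamma=-2\,dG(Jdf)$. So \eqref{dec} holds with
$$\varphi=-2Gf,\qquad J\beta=\Lambda f,\qquad \Lambda=2[J,G]\,d.$$
The scalar Green function is bounded below and $f>0$, so $\varphi\le C$. As
$\varphi$ has mean zero, $\|\varphi\|_{L^1}\le C$.

Modulo smoothing operators, $[J,G]=G[\Box,J]G$. If $\nabla$ is the Levi-Civita
connection, then $[\Box,J]=-2\sum_j(\nabla_{e_j}J)\nabla_{e_j}$ up to terms of order
zero. Thus $\Lambda$ is a classical pseudodifferential operator of order $-2$, with
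principal symbol
$$4\,|\xi|^{-4}q_x(\xi),\qquad q_x(\xi)=(\nabla_\xi J)\xi,$$
where vectors and covectors are identified by $g$. Every almost K\"ahler structure
satisfies $(\nabla_{JX}J)JY=-(\nabla_XJ)Y$. So $q_x(J\xi)=-q_x(\xi)$. This says that
each component of $q_x$ is the real part of a holomorphic quadratic polynomial.

In particular $q_x$ is harmonic. The inverse Fourier transform of
$q_x(\xi)|\xi|^{-4}$ on $\mathbb R^4$ is then a universal multiple of
$q_x(z)|z|^{-4}$ \cite[Ch.~III, \S3]{St}. By the standard kernel estimates
\cite[Ch.~7, \S2]{T}, the kernel $K$ of $\Lambda$ is smooth off the diagonal, and for
$y=\exp_xz$ near $x$,
\begin{equation}\label{kernel}
K(x,y)=c\,\frac{q_x(z)}{|z|^4}+O(|z|^{-1}),\qquad|\nabla_yK(x,y)|\le C|z|^{-3},
\end{equation}
uniformly in $x$.

Fix a smooth nonincreasing function $\vartheta$, equal to $1$ on $[0,\frac12]$ and
to $0$ on $[1,\infty)$. For $r\le r_0/2$ put $\vartheta_r=\vartheta(|z|/r)$. Since
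$\Lambda1=0$,
$$\Lambda f(x)=\int_M\vartheta_rKf\,dV-\int_M\vartheta_rK\,dV
+\int_M(1-\vartheta_r)K\,(f-1)\,dV.$$
The function $\vartheta_r$ is an average of the indicator functions of the balls
$B_s$ with $r/2\le s\le r$. By \eqref{kernel} and Lemma \ref{cancel}, the first
integral is therefore bounded by $C\nu(x,r)$. The second is bounded by $Cr^2$, and
the third by $C\delta r^{-3}$ because of \eqref{fweak}. Taking
$\zeta=\vartheta_{2r}$ in \eqref{fweak} also gives
$\nu(x,r)\le C(r^2+\delta r^{-3})$. Hence
$$|\beta(x)|\le C(r^2+\delta r^{-3}).$$
We take $r=\delta^{1/5}$, or let $r\to0$ if $\delta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
By Lemma \ref{decomp} we can fix $\varepsilon=\varepsilon(M,\Omega,J)$ so small that
$\delta^2\le\varepsilon$ implies
\begin{equation}\label{small}
|h\wedge\Omega|\le\tfrac14\Omega^2,\qquad 32\kappa\sup_M|\beta|^2\le1.
\end{equation}
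Since $h$ is self-dual, $h\wedge\omega=f\,h\wedge\Omega$. So
$(\Omega+h)\wedge\omega\ge\frac34\tau\,dV_\omega$. Wedging \eqref{dec} with
$\omega$ and using \eqref{ident}, we get
$$-\Delta_\omega\varphi\ge\tfrac34\tau-2+\dv_\omega\beta.$$
We compare $\log f$ with the potential by setting
$$\Psi=\log f-4\kappa\varphi,\qquad v=e^{4\Psi}.$$
Lemma \ref{twy} gives
$\Delta_\omega\Psi\ge2\kappa\tau+4\kappa\dv_\omega\beta-C_F$. Multiply by $v$ and
integrate by parts. Using \eqref{compare} and \eqref{small}, we find
\begin{align*}
\int_Mv\,\big(4|d\Psi|_\omega^2+2\kappa\tau\big)\,dV_\omega
&\le\int_Mv\,\big(16\kappa|d\Psi|_\omega|\beta|_\omega+C_F\big)\,dV_\omega\\
&\le\int_Mv\,\big(2|d\Psi|_\omega^2+32\kappa^2|\beta|^2\tau+C_F\big)\,dV_\omega\\
&\le\int_Mv\,\big(2|d\Psi|_\omega^2+\kappa\tau+C_F\big)\,dV_\omega.
\end{align*}
Now $|d\Psi|\le|d\Psi|_\omega^2+f$ and $f\le C_F\tau$, and the measures $dV_\omega$
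and $dV$ are comparable. It follows that $\int_M|dv|\,dV\le C_F\int_Mv\,dV$. The
Sobolev embedding $W^{1,1}\subset L^{4/3}$ for the fixed metric $g$ yields
\begin{equation}\label{reverse}
\|v\|_{L^{4/3}}\le C_1\|v\|_{L^1},\qquad C_1=C_1(M,\Omega,J,\|F\|_{C^2}).
\end{equation}

We now absorb the $L^1$ norm, following the idea of \cite{GPSS}. We have
$\max(\Psi,0)\le f+4\kappa|\varphi|$, and the right side is bounded in $L^1$. So for
some $L\le C_F$ the set $\{\Psi>L\}$ has volume at most $(2C_1)^{-4}$. By H\"older's
inequality on this set and \eqref{reverse},
$$\|v\|_{L^1}\le e^{4L}V+\frac1{2C_1}\|v\|_{L^{4/3}}
\le e^{4L}V+\frac12\|v\|_{L^1}.$$
Hence $\|v\|_{L^{4/3}}\le C_F$. Since $\varphi\le C$, we have $f^4\le Cv$, and so
\begin{equation}\label{start}
\int_Mf^{16/3}\,dV\le C_F.
\end{equation}

This is enough to start a Moser iteration. By Lemma \ref{twy} and \eqref{compare},
$\Delta_\omega\log f\ge-C_Ff$. Testing against $f^p$ with $p\ge4$ gives
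$p\int_Mf^p|d\log f|^2_\omega\,dV\le C_F\int_Mf^{p+1}dV$. Therefore
\begin{align*}
\int_M|df^p|\,dV&\le p\Big(\int_Mf^p|d\log f|_\omega^2\,dV\Big)^{1/2}
\Big(\int_M2f^{p+1}dV\Big)^{1/2}\\
&\le C_F\,p\int_Mf^{p+1}dV.
\end{align*}
Put $p_j=3+(4/3)^{j+1}$ and $I_j=\int_Mf^{p_j+1}dV$. Then $p_0+1=16/3$ and
$p_{j+1}+1=4p_j/3$. The Sobolev embedding and the lower bound on $f$ give
$I_{j+1}^{3/4}\le C_F\,p_jI_j$. Thus
$$(3/4)^{j+1}\log I_{j+1}\le(3/4)^j\log I_j+(3/4)^j\log(C_F\,p_j).$$
The last terms are summable, and $(3/4)^j\log I_j\to\frac43\log\sup_Mf$. With
\eqref{start} we conclude that $f\le C_F$. As $\lambda_1\lambda_2=e^F$, both
eigenvalues are bounded above and below.

By \eqref{small}, the forms $\Omega+h$ lie in a compact family of symplectic forms
taming $J$. For such data, a $C^0$ bound on $\omega$ implies bounds on all of its
derivatives (\cite{TWY}; see also \cite[Theorem 3.3]{TW1}). This proves (1).

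For (2) we use the following results of Donaldson \cite{D} (see also
\cite[\S2]{TW1}). Fix a maximal positive subspace of $H^2(M;\mathbb R)$, here
$\cH^+$. A volume form is then the square of at most one compatible symplectic form
with class in $[\Omega]+\cH^+$. The volume forms which arise in this way form an
open set in the $C^\infty$ topology. The path $\sigma_s=(1-s)\Omega^2+s\sigma$,
$0\le s\le1$, satisfies $\|\sigma_s-\Omega^2\|_*\le\varepsilon$. So the set of $s$ for
which a solution exists is open, contains $0$, and is closed by (1).
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{secthm}

If $b^+=1$, every symplectic form taming $J$ is cohomologous to a compatible one.
This is proved in \cite[\S1]{O}, using \cite{LZ}. Since $\cS$ depends only on $J$ and
$[\Omega]$, we assume from now on that $\Omega$ is compatible with $J$.

We will prove density by separation, in the manner of Sullivan \cite{Su} and
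Harvey-Lawson \cite{HL}. Currents act on $2$-forms, and are identified with
distributional $2$-forms by the $L^2$ product. A current is \emph{closed} if it
vanishes on exact forms. In a unitary frame, $J$-invariant forms are Hermitian
$2\times2$ matrices, with $\Omega$ corresponding to the identity, and
$$\langle A,A'\rangle=\operatorname{tr}(AA'),\qquad A\wedge A=(\det A)\,\Omega^2,\qquad
\langle A,*A\rangle=2\det A.$$
A \emph{positive current} has the form $P=A\mu$, where $\mu$ is a finite positive
measure and $A$ is a measurable invariant form with $A\ge0$ and
$\operatorname{tr}A=1$. Thus $P(\Omega)=\mu(M)$. By the spectral theorem,
$A(x)=\int\ell\,d\lambda_x(\ell)$ for probability measures $\lambda_x$ on the set of
forms $\ell=e\wedge Je$ with $e\in T^*_xM$ and $|e|=1$. We put
$d\lambda=d\lambda_x\,d\mu(x)$.

The operator $Rdd^*$ on anti-invariant forms is elliptic, with kernel $\cZ_J^-$
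\cite[\S2]{O}. Let $G^-$ be its generalized inverse, which is zero on $\cZ_J^-$, and
let $\mathcal B=dd^*G^-$. This operator has order zero, and $R\mathcal B\alpha=\alpha$
for anti-invariant $\alpha\perp\cZ_J^-$. Exact forms are orthogonal to $\cZ_J^-$.
Therefore
\begin{equation}\label{lift}
\alpha\ \text{exact}\quad\Longrightarrow\quad
(1-\mathcal BR)\alpha\ \text{is exact and $J$-invariant}.
\end{equation}

Let $S_r=(1+r^2\Box)^{-3}$. For nearby points $x,y$ let $\Pi_{yx}$ be parallel
transport from $y$ to $x$, and write $\varrho=d_g(x,y)$. We quote four results from
\cite{O}. They hold on every closed almost Hermitian four-manifold, for all small
$r>0$, with positive constants $c,C$ independent of $r$ and of the points.

\begin{enumerate}
\item[(a)] (The test forms of \cite[\S3]{O}.) For each $x$ and $r$ there is a smooth
function $w$ with
$$(1-\mathcal BR)\,dd^cw\ge\big(c\,r^{-2}\one_{B_r(x)}-C\big)\Omega.$$
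The lift in \cite{O} also contains the projection onto $\cZ_J^-$, which vanishes on
$Rdd^cw$.
\smallskip

\item[(b)] (The kernel lemma and the angular identity of \cite[\S4]{O}.) The kernel
$K_r$ of $S_r^2$ is continuous, and $|K_r(x,y)|\le Cr^{-4}(1+\varrho/r)^{-6}$. For
forms $\ell$ at $x$ and $\ell'$ at $y$ as above,
$$\langle\ell,*K_r(x,y)\ell'\rangle\ge
c\,r^{-4}\one_{\{\varrho<r\}}|\ell-\Pi_{yx}\ell'|^2-Cr^{-2}(1+\varrho/r)^{-6}.$$

\item[(c)] (The relative projection estimate of \cite[\S4]{O}.) Let $R'$ be $R$ or
$1-R$. If $W$ is a distributional $2$-form with $R'W=0$ and $S_rW\in L^2$, then
$\|R'S_rW\|_{L^2}\le Cr\|S_rW\|_{L^2}$.
\smallskip

\item[(d)] (Closedness of the positive-density part, \cite[\S5]{O}.) Let $P$ be a
positive current and let $Q\in L^2$ be anti-invariant, with $P+Q$ closed. Suppose
that $\mu(B_r(x))\le Cr^2$ for all $x$ and that
\begin{equation}\label{angular}
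\iint_{\varrho<r}|\ell-\Pi_{yx}\ell'|^2\,d\lambda(x,\ell)\,d\lambda(y,\ell')\le Cr^4.
\end{equation}
Then $\lim_{r\to0}r^{-2}\mu(B_r(x))$ exists for every $x$. If $E$ is the set where
this limit is positive, then $\one_EP$ is closed.
\end{enumerate}

The next lemma is an almost complex version of Boucksom's bound for the absolutely
continuous part of a current \cite{B}. The construction of $Q$ and the estimates for
it follow \cite[\S\S2--4]{O}, where $P$ is assumed to vanish on all closed invariant
forms. We give the details because our hypothesis is weaker.

\begin{lemma}\label{current}
Assume that $h_J^-=b^+-1$. Let $P=A\mu$ be a positive current which vanishes on all
exact $J$-invariant forms, and let $\mu=\theta\,dV+\mu_s$ be the Lebesgue
decomposition. Then $\det A=0$ almost everywhere for $\mu_s$, and
$$4V\int_M\theta^2\det A\,dV\le\mu(M)^2.$$
\end{lemma}

\begin{proof}
Here constants may depend on $P$. Applying $P$ to the form in (a) and using
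\eqref{lift}, we get $\mu(B_r(x))\le Cr^2$. Put
$$e_r(x)=r^{-2}\int_M(1+\varrho/r)^{-6}\,d\mu(y).$$
Summing over dyadic annuli shows that $e_r\le C$. It also shows that $e_r(x)\to0$ at
every point where $r^{-2}\mu(B_r(x))\to0$.

Define $Q(\alpha)=-P(\mathcal BR\alpha)$. Then $Q$ is anti-invariant, hence
self-dual, and it vanishes on $\cZ_J^-$. By \eqref{lift}, $P+Q$ is closed. Both $P$
and $Q$ lie in the Sobolev space $H^{-3}$, which $S_r$ maps into $H^3$.

Let $P'$ be the restriction of $P$ to any Borel set. By (b) and the bound on $e_r$,
$\|S_rP'\|_{L^2}\le C/r$. Let $W\in H^{-3}$ be anti-invariant. Splitting $S_rP'$ and
$S_rW$ by $R$ and $1-R$, and applying (c), we obtain
\begin{equation}\label{cross}
|(S_rP',S_rW)_{L^2}|\le Cr\|S_rP'\|_{L^2}\|S_rW\|_{L^2}\le C\|S_rW\|_{L^2}.
\end{equation}

Suppose that $T=P'+Q$ is closed, and let $k^+$ and $k^-$ be the self-dual and
anti-self-dual parts of its harmonic projection. Then $S_rT-k^+-k^-$ is coexact, so
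$$(S_rT,*S_rT)_{L^2}=\|k^+\|_{L^2}^2-\|k^-\|_{L^2}^2.$$
By hypothesis $\cH^+=\mathbb R\Omega\oplus\cZ_J^-$, and $T$ vanishes on $\cZ_J^-$. So
$k^+$ is a multiple of $\Omega$, and $\|k^+\|_{L^2}^2=P'(\Omega)^2/(2V)$. It follows
that
\begin{equation}\label{index}
(S_rP',*S_rP')_{L^2}+2(S_rP',S_rQ)_{L^2}+\|S_rQ\|_{L^2}^2\le\frac{\mu(M)^2}{2V}.
\end{equation}

First take $P'=P$. Let $\mathcal A_r$ be the left side of \eqref{angular}. By (b),
\eqref{cross} and \eqref{index},
$$c\,r^{-4}\mathcal A_r+\|S_rQ\|_{L^2}^2\le C+C\|S_rQ\|_{L^2}.$$
So $S_rQ$ is bounded in $L^2$. Hence $Q\in L^2$ and \eqref{angular} holds.

For any unit $2$-form $m$ at $x$,
$$\int|\ell-m|^2\,d\lambda_x(\ell)=2-2\langle A,m\rangle\ge1-|A|^2=2\det A.$$
Thus \eqref{angular} implies
$$\int_M\det A(x)\,\frac{\mu(B_r(x))}{r^4}\,d\mu(x)\le C.$$
The ratio $r^{-4}\mu(B_r(x))$ tends to infinity for $\mu_s$-almost every $x$. By
Fatou's lemma, $\det A=0$ almost everywhere for $\mu_s$.

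The same ratio has a finite limit almost everywhere for $dV$, so the set $E$ in (d)
has volume zero. Now take $P'=\one_{M\setminus E}P$. Its absolutely continuous part is
$\theta A$. By (d), $P'+Q$ is closed, so \eqref{index} applies. For smooth
anti-invariant $W$ we have
$$(S_rP',S_rW)_{L^2}=P'(S_r^2W)\longrightarrow P'(W)=0.$$
Approximating $Q$ in $L^2$ and using \eqref{cross}, we see that the middle term of
\eqref{index} tends to $0$. The first term equals
$$\int_{M\setminus E}\big\langle A(x),*(S_r^2P')(x)\big\rangle\,d\mu(x).$$
By (b) the integrand is at least $-Ce_r(x)$. So it is uniformly bounded below, and
its lower limit is nonnegative on $M\setminus E$.

By Lebesgue's differentiation theorem, $dV$-almost every $x$ has the following
property. If $\alpha$ is a smooth form with $\alpha(x)=\theta(x)A(x)$, then the total
variation of $P'-\alpha$ on $B_s(x)$ is $o(s^4)$. At such a point the bound on
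$|K_r|$ gives $S_r^2(P'-\alpha)(x)\to0$, while $S_r^2\alpha\to\alpha$ uniformly. So the
integrand tends to $2\theta\det A$ there. Fatou's lemma and \eqref{index} now give
$2\int_M\theta^2\det A\,dV\le\mu(M)^2/(2V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(1) Let $\sigma_0=\omega_0^2\in\cS$. Apply Proposition \ref{mainprop} with
$\omega_0$ as the background form. Its space of self-dual harmonic forms is
$\mathbb R\omega_0\oplus\cZ_J^-$. Every $\sigma\in\cV$ with $\|\sigma-\sigma_0\|_*$
small is therefore the square of a compatible form $\omega$ which obeys the stated
bounds, with $[\omega]=[a\omega_0+\alpha]$ for some $a\in\mathbb R$ and
$\alpha\in\cZ_J^-$. From $0=\int_M\omega\wedge\alpha=\int_M\alpha^2$ we get
$\alpha=0$. The normalization of $\sigma$ gives $a^2=1$, and $a>0$ because
$\omega\wedge\omega_0>0$. So $\sigma\in\cS$.

\smallskip

(2) Write $\sigma=e^F\Omega^2$. Consider the space of smooth $J$-invariant forms with
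the $C^0$ norm, and its subset
$$\mathcal C=\{\alpha:\ \alpha>0,\ \det\alpha>te^F\}.$$
This set is nonempty and open. It is convex, since $\sqrt{\det}$ is concave on
positive matrices. We must show that $\mathcal C$ meets the affine space of closed
invariant forms in $[\Omega]$.

Suppose not. The Hahn-Banach theorem gives a nonzero continuous functional $P$ which
vanishes on exact invariant forms and satisfies
\begin{equation}\label{sep}
P(\Omega)\le P(\alpha)\qquad\text{for all }\alpha\in\mathcal C.
\end{equation}
Extend $P$ by zero on anti-invariant forms. The set $\mathcal C$ is stable under
adding semipositive forms, so $P=A\mu$ is a positive current, with $\mu(M)>0$.

Fix $t'\in(t,1)$. Then \eqref{sep} also holds for every bounded measurable
$\alpha\ge0$ with $\det\alpha\ge t'e^F$. To see this, approximate $\alpha$ in
$L^1(\mu)$ by continuous forms. Project these in each fiber onto the closed convex
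set $\{\alpha\ge0,\ \det\alpha\ge t'e^F\}$, which preserves continuity and does not
increase the distance to $\alpha$. Then approximate uniformly by smooth forms, which
lie in $\mathcal C$ because $t'>t$.

For $s>0$ we take, in matrix notation,
$$\alpha=\big(t'e^F\det(A+sI)\big)^{1/2}(A+sI)^{-1}.$$
Then $\det\alpha=t'e^F$ and
$\langle A,\alpha\rangle\le2\big(t'e^F\det(A+sI)\big)^{1/2}$. Let $s\to0$. Using both
assertions of Lemma \ref{current} and $\int_Me^FdV=V$, we obtain
\begin{align*}
\mu(M)&\le2\sqrt{t'}\int_M(e^F\det A)^{1/2}\,d\mu
=2\sqrt{t'}\int_Me^{F/2}\,\theta\,(\det A)^{1/2}\,dV\\
&\le2\sqrt{t'}\,\Big(V\int_M\theta^2\det A\,dV\Big)^{1/2}\le\sqrt{t'}\,\mu(M).
\end{align*}
This is impossible, and (2) follows. If $\sigma'\ge t\sigma$ and both lie in $\cV$,
then $\int_M|\sigma'-\sigma|\le2(1-t)\int_M\sigma$. So $\cS$ is dense for the $L^1$
norm. By (1) it is also open for this norm.

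\smallskip

(3) We may assume $\eta<V$. Put $L=2V/\eta$ and take triangulations of $M$ with mesh
tending to zero. Choose smooth functions $0\le\psi_k\le L$ which have average $1$ on
each top-dimensional simplex of the $k$-th triangulation, and whose supports have
volume at most $\eta$. Then $\psi_k\to1$ weakly.

Choose $t<1$ with $(1-t)L\le\frac12$. By (2) there is $\sigma'\in\cS$ with
$\sigma'\ge t\sigma$. Define
$$\sigma_k=\sigma+\psi_k\,(\sigma'-\sigma+c_k\sigma),\qquad
c_k=\frac{\int_M\psi_k(\sigma-\sigma')}{\int_M\psi_k\,\sigma}.$$
Then $\int_M\sigma_k=\int_M\sigma$ and $c_k\to0$. For large $k$ we have
$\sigma_k\ge\sigma/4$, so $\sigma_k\in\cV$. The densities of the $\sigma_k$ are
uniformly bounded, and $\sigma_k\to\sigma'$ weakly. By \eqref{weak} and (1),
$\sigma_k\in\cS$ for large $k$. Outside the support of $\psi_k$ we have
$\sigma_k=\sigma$, which proves (3).

\smallskip

Finally, suppose that $h_J^-<b^+-1$. Take a nonzero $h\in\cH^+$ orthogonal to
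$\mathbb R\Omega\oplus\cZ_J^-$. The form $(1-\mathcal BR)h$ is closed, invariant and
cohomologous to $h$. For small $s>0$ and a suitable $a>0$, the form
$\omega_1=a\big(\Omega+s(1-\mathcal BR)h\big)$ is compatible and has
$\omega_1^2\in\cV$. The class $[\Omega]-[\omega_1]$ is represented by a nonzero
element of $\cH^+$, so its square is positive. Apply Lemma \ref{stab} with $\omega_1$
as the background form. It shows that $\|\omega^2-\omega_1^2\|_*$ has a positive lower
bound as $\omega$ ranges over the compatible forms in $[\Omega]$. So $\omega_1^2$ is
not in the closure of $\cS$.
\end{proof}

\bigskip

\noindent{\bf Acknowledgements:} The absorption argument in Section \ref{secprop} was
suggested by \cite{GPSS}. The second order inequality and the higher order estimates
are those of \cite{TWY}. The regularization and splitting of currents in Section
\ref{secthm} are due to \cite{O}.

\end{document}
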